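\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{\large\bf Classical resonances and fractal weak localization\\
in an open chaotic system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how accurately the classical Ruelle-Pollicott resonances describe
quantum spectral correlations in the 2-D $n$-disk billiard, and what they miss.
The autocorrelation of the exact transmission amplitude is averaged over the
probe positions and over a band of wave vectors of order $K$. If there are no
eclipses and the repeller has partial dimension $\delta<1/2$, we prove that it
differs from the classical resonance term by $O(K^{\delta-2})$. For almost all
disk radii this exponent is sharp, and we obtain the leading correction. It
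comes entirely from Sieber-Richter pairs of rays, it lowers the mean
transmission, and it is delayed by twice the Ehrenfest time. Weak localization
is thus derived from the wave equation for an individual chaotic scatterer,
with no disorder and no assumption about which pairs of rays interfere.
\end{abstract}

\noindent PACS: 05.45.Mt, 03.65.Sq, 03.65.Nk

\section{Introduction}

The transmission through an open chaotic system fluctuates irregularly with
the wave vector, yet its correlations remember the classical motion. Lu, Pance,
Pradhan and Sridhar \cite{Lu,Pance} found in microwave experiments and
simulations that the spectral autocorrelation of the $n$-disk billiard is
described by the Ruelle-Pollicott (RP) resonances of the repeller. Their
explanation rests on the diagonal approximation \cite{Berry}, in which
interference between different rays is discarded; see also \cite{Agam}. They
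pointed out that quantum interference must correct the correspondence, but did
not determine the correction.

Semiclassical transport theory suggests its origin. A ray that nearly retraces
part of its path has a partner that runs through the enclosed loop in the
opposite sense \cite{AL,SR}. We call these Sieber-Richter (SR) pairs. The
existing calculations select such pairs and assume that the far more numerous
remaining pairs cancel. To our knowledge this assumption has not been proved
for any deterministic chaotic scatterer.

In this paper we control all pairs of rays in the $n$-disk system. The quantum
autocorrelation is shown to agree with the RP term up to $O(K^{\delta-2})$,
where $\delta$ is the partial dimension of the repeller. For almost all radii
we find the term of order $K^{\delta-2}$, with its sign, coefficient and line
shape. We work with the correlation of the complex amplitude, whose Fourier
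transform is the particle density considered in Ref.~\cite{Lu}.

The idea is that the average over the probes forces two interfering rays to
share a long beginning and a long end. For $\delta<1/2$ the remaining pairs can
be counted, and no cancellation among them is needed. A rigidity argument then
shows that only SR pairs are numerous enough to contribute. The results are
stated in Sec.~2 and proved in Sec.~3. Earlier work and limitations are
discussed in Sec.~4.

\section{Results for the $n$-disk system}

Let $D_1,\dots,D_n$, $n\ge3$, be hard disks with fixed centers and radii
$a=(a_1,\dots,a_n)$. The source $y$ and the detector $x$ range over two closed
disks $Y$ and $X$ of free space. We call these $n+2$ sets \emph{stations}, and
assume the no-eclipse condition
\begin{center}
(H1)\quad no straight line meets three stations.
\end{center}
Let $G(x,y,k)$ be the outgoing solution of $(\nabla^2+k^2)G=-\delta(x-y)$ that
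vanishes on the disks. We normalize the transmission amplitude $S_{21}$ as
\[
S(k)=e^{-i\pi/4}\sqrt{8\pi k}\;G(x,y,k),\qquad T(k)=|S(k)|^2 .
\]

\subsection{Calculation of the quantum spectrum}

A \emph{word} is a sequence of letters $1,\dots,n$ in which neighbors differ.
It may be empty. Its length is $|\alpha|$ and its reverse is $\bar\alpha$.
Concatenations are always understood to be words. By (H1), each word $\alpha$
codes exactly one ray from $y$ to $x$ \cite{Ikawa,Morita}. Let $L_\alpha$ be
its length. Let $J_\alpha$ be its spreading, the width at $x$ of a pencil of
rays per unit angle at $y$.

The sum $\sum_\alpha J_\alpha^{-s}$ has an exponent of convergence $\delta>0$.
This is the Hausdorff dimension of the repeller in the unstable direction. Our
second assumption is Ikawa's condition
\begin{center}
(H2)\quad $\delta<1/2$.
\end{center}
A flight from $D_i$ to $D_j$ multiplies $J$ by at least
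$1+2\,{\rm dist}(D_i,D_j)/a_i$. Hence (H2) holds if
$\sum_{j\ne i}(1+2\,{\rm dist}(D_i,D_j)/a_i)^{-1/2}<1$ for each $i$. This
covers the 3-disk system with separation $R/a=4\sqrt3$ and the 4-disk system
with $R/a=4\sqrt2$ of Ref.~\cite{Lu}, taken in the full plane. In both, (H1)
holds for suitably placed distant probes.

\begin{proposition}
Under {\rm(H1)} and {\rm(H2)}, uniformly on $X\times Y$,
\begin{equation}\label{ray}
S(k)=\sum_\alpha(-1)^{|\alpha|}J_\alpha^{-1/2}e^{ikL_\alpha}
\Big(1+\frac{b_\alpha}{ik}\Big)+O(k^{-2}).
\end{equation}
The functions $b_\alpha(x,y)$ are real, and they and each of their derivatives
are $O(1+|\alpha|)$.
\end{proposition}

This is Ikawa's construction \cite{Ikawa} for a point source. It is derived in
Sec.~3.2.

\subsection{Spectral autocorrelation $C(\kappa)$}

Fix smooth nonnegative weights $\phi,\chi_X,\chi_Y$ of integral one, with
compact supports in $(0,\infty)$, $X$ and $Y$. Write
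\[
\langle F\rangle=\int\frac{dk}{K}\,\phi\Big(\frac kK\Big)
\iint F\,\chi_X(x)\chi_Y(y)\,dx\,dy .
\]
The quantum autocorrelation and its classical counterpart are
\begin{equation}\label{defC}
C_K(\kappa)=\big\langle S(k+\tfrac\kappa2)\,S(k-\tfrac\kappa2)^*\big\rangle,
\qquad
C_{cl}(\kappa)=\Big\langle\sum_\alpha\frac{e^{i\kappa L_\alpha}}{J_\alpha}\Big\rangle .
\end{equation}

Three classical constants describe their difference. The Ruelle zeta-function
$\prod_p(1-e^{i\kappa L_p}\Lambda_p^{-s})^{-1}$ is a product over prime
periodic orbits, of length $L_p$ and expansion factor $\Lambda_p>1$. For small
$\kappa$ it has a pole at
\begin{equation}\label{deltak}
s=\delta(\kappa)=\delta+i\kappa/\lambda-\tfrac12\sigma^2\kappa^2+O(\kappa^3).
\end{equation}
This defines a Lyapunov exponent $\lambda>0$ and a variance $\sigma^2$. Next,
an ordered pair of words is an \emph{SR pair} if
\begin{equation}\label{SRpair}
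\alpha=u\,E\,w\,\bar E\,\bar v,\qquad \beta=u\,E\,\bar w\,\bar E\,\bar v,
\end{equation}
where $|E|\ge2$ and the loop $w$ has different first and last letters. The
encounter $E$ is taken as long as possible, which makes the decomposition
unique. The third constant measures how many such pairs have nearly equal
lengths:
\begin{equation}\label{defW}
W=\lim_{\eps\to0}\ \eps^{\delta-2}\Big\langle
\sum_{\text{SR pairs},\ |L_\alpha-L_\beta|\le\eps}(J_\alpha J_\beta)^{-1/2}\Big\rangle .
\end{equation}

\begin{theorem}
Assume {\rm(H1)} and {\rm(H2)}. The following hold as $K\to\infty$, uniformly
for $\kappa$ in any bounded real interval.

{\rm(i)} For every configuration, $C_K(\kappa)=C_{cl}(\kappa)+O(K^{\delta-2})$.

{\rm(ii)} For any centers and Lebesgue almost all admissible radii, the limit
\eqref{defW} exists, $0<W<\infty$, $\sigma^2>0$, and
\begin{equation}\label{main}
C_K(\kappa)=C_{cl}(\kappa)-\Gamma(3-\delta)\cos\frac{\pi\delta}{2}\;W\,
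\langle k^{\delta-2}\rangle\,
e^{2i\kappa t_E-2\sigma^2\kappa^2\ln K}+o(K^{\delta-2}),
\end{equation}
where $t_E=\lambda^{-1}\ln K$ is the Ehrenfest time.
\end{theorem}

In particular the mean transmission $\langle T\rangle=C_K(0)$ approaches its
classical value from below, and the deficit is asymptotic to a constant times
$K^{\delta-2}$.

\subsection{Classical resonances}

Let $x_t(y,\theta)$ be the position at time $t$ of a unit speed particle
launched from $y$ at angle $\theta$. On the rays with code $\alpha$ one has
$dx=J_\alpha\,dt\,d\theta$. Hence
\[
C_{cl}(\kappa)=\int_0^\infty e^{i\kappa t}\rho(t)\,dt,\qquad
\rho(t)=\iint\chi_X(x_t(y,\theta))\,\chi_Y(y)\,d\theta\,dy .
\]
This is a matrix element of the resolvent of the billiard flow. For smooth
observables supported near the repeller, such matrix elements continue
meromorphically to the complex plane, with poles among the RP resonances
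$\gamma_j$ \cite{DSW}. Our observables reduce to that case by a partition of
unity. The part that escapes in bounded time contributes an entire function.
The rest is carried near the repeller in bounded time, and by (H1) without
grazing.

Thus $C_{cl}$ is meromorphic, with poles only at $i\kappa=\gamma_j$. A simple
pole gives a term proportional to $1/(\gamma_j-i\kappa)$, the complex form of
the Lorentzians in Ref.~\cite{Lu}.

\section{Quantum and classical correlations}

We now prove these statements. The constants implied by $\lesssim$, $\asymp$
and $O(\cdot)$ do not depend on the words, the probe positions or $K$, unless
stated otherwise. They are locally uniform in the radii.

\subsection{Stability of rays}

We first collect the usual estimates for open dispersing billiards
\cite{Ikawa,Morita}. The ray with code $\alpha=\alpha_1\dots\alpha_m$ between
two points on stations is the shortest broken line with vertices
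$z_j\in D_{\alpha_j}$. By (H1) its reflection angles $\varphi_j$ stay away from
$\pi/2$. Let $\ell_0,\dots,\ell_m$ be the lengths of its legs. Use the arc
lengths of the $z_j$, scaled by $\cos\varphi_j$, as variables. The Hessian $H$
of the length is then tridiagonal, with
\begin{equation}\label{hess}
H_{jj}=\frac1{\ell_{j-1}}+\frac1{\ell_j}+\frac{2}{a_{\alpha_j}\cos\varphi_j},
\qquad |H_{j,j+1}|=\frac1{\ell_j},
\end{equation}
and
\begin{equation}\label{corner}
J_\alpha=\ell_0\cdots\ell_m\det H,\qquad
|(H^{-1})_{1m}|=(\ell_1\cdots\ell_{m-1}\det H)^{-1}.
\end{equation}
The matrix $H$ is strictly diagonally dominant, uniformly in $m$. So
$|(H^{-1})_{ij}|\lesssim\vartheta^{|i-j|}$ with $\vartheta<1$, and the implicit
function theorem applies uniformly in the supremum norm. This has three
consequences.

(R1) The reflection points are holomorphic in the end points and radii, on a
complex neighborhood independent of the word. Changing the letters or end data
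$p$ places away moves a reflection point by $O(\vartheta^p)$. The same holds
for the pivots of $H$, whose product is $\det H$.

(R2) Fix $(x_0,y_0)\in X\times Y$, and let $\Lambda_\alpha$ and $L^0_\alpha$ be
the values of $J_\alpha$ and $L_\alpha$ there. Then
$J_\alpha\asymp\Lambda_\alpha\asymp\Lambda_{\bar\alpha}$ and
$\Lambda_{\alpha\beta}\asymp\Lambda_\alpha\Lambda_\beta$. For long words
$\ln\Lambda_\alpha\asymp|\alpha|$.

(R3) All derivatives of $z_j$, $L_\alpha$ and $\ln J_\alpha$ with respect to
the end points are bounded. For $\ln J_\alpha$ this follows from
$\partial\ln\det H={\rm tr}\,H^{-1}\partial H$. The mixed second derivative of
$L_\alpha$ in the two end points is $J_\alpha^{-1}$ times the tensor product of
unit normals to the end legs. So every derivative of $L_\alpha$ that involves
both end points is $O(\Lambda_\alpha^{-1})$.

Let $\alpha^-$ be $\alpha$ without its first letter. By (R1), the functions
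$f=\ln(\Lambda_\alpha/\Lambda_{\alpha^-})$ and $\tau=L^0_\alpha-L^0_{\alpha^-}$
extend to H\"older functions of infinite words. The pressure of $-\delta f$
vanishes. Its Gibbs measure $\mu$ gives mass $\asymp\Lambda_P^{-\delta}$ to the
set of infinite words that begin with $P$ \cite{PP}. An infinite word has
boundedly many prefixes with $\Lambda$ in a given dyadic range. Hence
\begin{equation}\label{gibbs}
\#\{E:\Lambda_E\le1/\eps\}\lesssim\eps^{-\delta},\qquad
\sum_{B=P\cdots,\ \Lambda_B\ge1/\eps}\Lambda_B^{-1}
\lesssim\Lambda_P^{-\delta}\,\eps^{1-\delta}.
\end{equation}
By (H2), $\sum_{|\alpha|=m}\Lambda_\alpha^{-1/2}$ decays exponentially in $m$.

\subsection{The ray expansion}

Two known results on the Helmholtz equation are used.

The first concerns one convex obstacle (\cite[Appendix II]{Gerard},
\cite[Sec.~6]{NSZ}). Let ${\cal H}_j(e^{ik\Phi}b)$ be the outgoing solution
outside $D_j$ alone with boundary value $e^{ik\Phi}b$, where $\Phi$ is real.
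From each boundary point draw the outgoing, possibly tangent, half-line with
tangential velocity $\Phi'$. Suppose that the half-lines passing near a compact
set outside $D_j$ are uniformly non-tangent and form a diverging fan. Then on
that set the solution is given to all orders by the geometrical optics series
along these half-lines. The estimates hold with derivatives, uniformly for
$\Phi$ and $b$ in bounded sets of $C^\infty$.

The second is that, without eclipses, the cut-off resolvent of the whole planar
system is bounded by a power of $k$ for large real $k$ \cite{Vacossin}.

For each word define, along the last legs of the rays to the other stations,
\[
\psi_\alpha=(-1)^{|\alpha|}J_\alpha^{-1/2}e^{ikL_\alpha}
\sum_{p<N}b_{\alpha,p}(ik)^{-p},\qquad
2\nabla L_\alpha\cdot\nabla b_{\alpha,p}
=-J_\alpha^{1/2}\nabla^2(J_\alpha^{-1/2}b_{\alpha,p-1}).
\]
Here $b_{\alpha,0}=1$, the $b_{\alpha,p}$ are continuous across reflections,
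and $\psi_\emptyset$ is the truncated Hankel expansion of the free amplitude.
All coefficients are real. The bounds on $L_\alpha$ and $\ln J_\alpha$ in (R3)
persist along the legs, where the wave fronts have bounded curvature. Each
$b_{\alpha,p}$ is a bounded term plus $|\alpha|$ integrals over legs. By
induction on $p$, it and its derivatives are $O((1+|\alpha|)^p)$.

Let $\tilde\psi_\emptyset$ be the exact free amplitude, and put
$\tilde\psi_{\alpha j}=-{\cal H}_j(\psi_\alpha|_{\partial D_j})$. On the lit
side of $D_j$ the half-lines are the reflected rays. At the tangent points and
on the dark side they continue the incident rays, and by (H1) these miss all
other stations. So near the stations other than its last disk,
\[
\tilde\psi_\alpha-\psi_\alpha
=O\big(k^{-N'}(1+|\alpha|)^{N}\Lambda_\alpha^{-1/2}\big)
\]
in $C^2$, where $N'\to\infty$ with $N$. These errors are summable by (H2).

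The sum $\sum_\alpha\tilde\psi_\alpha$ is outgoing and has the correct source.
On $\partial D_j$ it equals $\sum(\tilde\psi_\alpha-\psi_\alpha)$, taken over
the words not ending in $j$, which is $O(k^{-N'})$. For $N$ large, the
resolvent bound and elliptic regularity show that it differs from $S$ by
$O(k^{-2})$ on $X$. This proves \eqref{ray}, with $b_\alpha=b_{\alpha,1}$.

\subsection{Length differences}

A \emph{past} $P$ is a probe point followed by a finite word, or a
left-infinite word. \emph{Futures} are reversed pasts. Let $\Phi_P(z)$ be the
length of the ray with past $P$ that ends at $z$. For infinite $P$ it is
defined up to a constant, by (R1), and these constants cancel in every
difference below. The function $\Phi_P$ has unit gradient and bounded second
derivatives. It is convex, being a partial minimum of a convex function. We
write $L(PER)$ for the length of the ray with past $P$, block $E$ and future
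$R$.

\begin{lemma}\label{four}
{\rm(a)} Let $|E|\ge2$. Let $P,P'$ end at different stations, and let $R,R'$
begin at different stations. Then
\[
{\cal Q}=L(PER)-L(P'ER)-L(PER')+L(P'ER')
\]
satisfies $|{\cal Q}|\asymp\Lambda_E^{-1}$. If the radii decrease to zero at
arbitrary relative rates, then $|{\cal Q}|\asymp\prod_ja_{E_j}$, with constants
depending on $|E|$.

{\rm(b)} Let two rays from a point $y$ on a station have different codes, with
longest common prefix $A$. Their length difference $\Delta$ satisfies
$|\nabla_y\Delta|\asymp\Lambda_A^{-1}$, and its higher $y$-derivatives are
$O(\Lambda_A^{-1})$.
\end{lemma}

\begin{proof}
(a) Put $g=\Phi_{P'}-\Phi_P$, $\tilde g=\Phi_{R'}-\Phi_R$ and $m=|E|$. For
$\theta,\theta'\in[0,1]$ consider the convex problem
\[
V(\theta,\theta')=\min_{z_j\in D_{E_j}}\Big[(\Phi_P+\theta g)(z_1)
+\sum_j|z_{j+1}-z_j|+(\Phi_R+\theta'\tilde g)(z_m)\Big].
\]
Let ${\bf p},{\bf p}'$ be the gradients of $\Phi_P,\Phi_{P'}$ at $z_1$, and let
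${\bf e}$ be the direction of the next leg. By (H1) these three unit vectors
are uniformly separated. Put ${\bf p}_\theta=(1-\theta){\bf p}+\theta{\bf p}'$.
At the minimum, $z_1$ lies on the boundary and ${\bf e}-{\bf p}_\theta$ points
along the outward normal. With a prime on $g$ denoting the arc length
derivative, it follows that
\[
\cos\varphi_1=\frac{1-{\bf e}\cdot{\bf p}_\theta}{|{\bf e}-{\bf p}_\theta|}\asymp1,
\qquad
|g'|=\frac{|({\bf p}'-{\bf p})\times({\bf e}-{\bf p})|}{|{\bf e}-{\bf p}_\theta|}\asymp1 .
\]
The same holds at $z_m$. The Hessian has the form \eqref{hess} except for its
first and last diagonal entries, which satisfy
$H_{11}-1/\ell_1\asymp1/a_{E_1}$ and $H_{mm}-1/\ell_{m-1}\asymp1/a_{E_m}$.
Differentiating the minimum twice gives
\begin{equation}\label{Qformula}
{\cal Q}=\iint\partial_\theta\partial_{\theta'}V\,d\theta\,d\theta'
=-\iint\frac{g'\,(H^{-1})_{1m}\,\tilde g'}{\cos\varphi_1\cos\varphi_m}\,d\theta\,d\theta' .
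\end{equation}
The integrand never vanishes, so its sign is constant. By \eqref{corner} and
(R1) its size is $\asymp\Lambda_E^{-1}$. The separation of the unit vectors
persists as the disks shrink, and the $j$th pivot is $\asymp1/a_{E_j}$. This
gives the second estimate.

(b) If $A$ is empty, the two rays leave toward different stations. Otherwise
interpolate as above between the two futures that follow $A$. The first
reflection point moves monotonically, at a speed
$\asymp|(H^{-1})_{1m}\tilde g'|\asymp\Lambda_A^{-1}$. Since $-\nabla_yL$ is the
launching direction, $|\nabla_y\Delta|\asymp\Lambda_A^{-1}$.

For the higher derivatives write $A=A'j$, and let $z,z'\in D_j$ be the last
reflection points of the two rays within $A$. Then
$\nabla_y\Delta=(\nabla_yL_{A'})(y,z)-(\nabla_yL_{A'})(y,z')$, and (R3)
applies.
\end{proof}

\subsection{Counting pairs of rays}

For $\alpha\ne\beta$, remove the longest common prefix $A$, and then the
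longest common suffix $B$ of what remains:
\[
\alpha=AwB,\qquad\beta=Aw'B,\qquad\Delta=L_\alpha-L_\beta .
\]
Suppose $w$ is empty. Deleting from $\beta$ the reflection points in $w'$
leaves a broken line with code $\alpha$. The first deleted point and the two
retained neighbors of the block lie on three different stations. By (H1) the
deletion therefore saves a length $\gtrsim1$. Thus $|\Delta|\gtrsim1$ whenever
$w$ or $w'$ is empty. In all other cases $w$ and $w'$ differ in their first
letters and in their last letters.

We shall see that a pair survives the averaging only if
\[
\eta_{\alpha\beta}=\Lambda_A^{-1}+\Lambda_B^{-1}+|L^0_\alpha-L^0_\beta|
\]
is not much larger than $1/K$. Let ${\cal N}(\eps)$ be the sum of
$(\Lambda_\alpha\Lambda_\beta)^{-1/2}$ over the pairs with
$\eta_{\alpha\beta}\le\eps$. Let ${\cal N}'(\eps)$ be the same sum without the
SR pairs.

\begin{lemma}\label{count}
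For every configuration ${\cal N}(\eps)\lesssim\eps^{2-\delta}$. For almost all
radii ${\cal N}'(\eps)=o(\eps^{2-\delta})$ as $\eps\to0$.
\end{lemma}

The second part needs a statement about infinite words. Fix nonempty $w,w'$
with different first and different last letters. By (R1), $\Delta$ has a
continuous limit $F(A,B;a)$ when $A$ becomes left-infinite and $B$
right-infinite. For a two-letter word $e$, let $Z(w,w',e)$ be the set of $B$
such that $F(A,B;a)=0$ for some $A$ ending in $e$. If $w'=\bar w$, we exclude
the $B$ that begin with $\bar e$, since they describe SR pairs. The set $Z$ is
compact.

\begin{lemma}\label{rigid}
For almost all radii satisfying {\rm(H1)} and {\rm(H2)}, every $Z(w,w',e)$ has
$\mu$-measure zero.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{count}]
By (H2) the function ${\cal N}$ is bounded, so we may take $\eps$ small. Then
$w,w'$ are nonempty and $A,B$ are long. The weight of a pair is
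$\asymp(\Lambda_w\Lambda_{w'})^{-1/2}\Lambda_A^{-1}\Lambda_B^{-1}$.

Fix $w$, $w'$, $B$ and the last two letters $e$ of $A$. If two words $A,A'$
both occur, their values of $\Delta$ differ by at most $2\eps$. This difference
is a quantity ${\cal Q}$ of Lemma \ref{four}(a), with $E$ the longest common
suffix of $A$ and $A'$. So all the words $A$ that occur share a suffix $E$ with
$\Lambda_E\gtrsim1/\eps$, and $\sum_A\Lambda_A^{-1}\lesssim\eps$. By
\eqref{gibbs} the sum over $B$ is $\lesssim\eps^{1-\delta}$. The sum over
$w,w'$ converges by (H2). This proves the first part.

For the second part, dominated convergence lets us fix $w,w',e$. Cover $Z$ by
finitely many cylinders with prefixes $P$ such that $\sum\Lambda_P^{-\delta}$
is as small as we wish. By compactness, for small $\eps$ every $B$ that occurs
in a non-SR pair begins with one of these $P$. By \eqref{gibbs} the bound
improves to $\eps^{2-\delta}\sum\Lambda_P^{-\delta}$.
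\end{proof}

\subsection{Absence of accidental coincidences}

Here we prove Lemma \ref{rigid}. The radii satisfying (H1) form an open set
${\cal U}$, which is connected because any radius may be decreased. By (R1),
$F(A,B;a)$ is analytic in $a\in{\cal U}$, with bounds uniform in $A,B$.

\medskip\noindent\emph{Step 1: for almost all radii, every zero of $F$ is an
identity in $a$.}
Work in a small ball about a point $a^0$ with $\delta=\delta(a^0)<1/2$, and
choose $\xi$ with $2\delta<\xi<1$. By \eqref{gibbs}, the pairs $(A,B)$ are
covered by $O(\eps^{-2\delta})$ products of cylinders with
$\Lambda\asymp1/\eps$ at $a^0$.

Throughout the ball, $\ln\Lambda_E$ changes by at most a small multiple of
$1+|E|$. By Lemma \ref{four}(a), $F$ therefore varies on each product by
$O(\eps^{\xi'})$ for some $\xi'>\xi$. Interpolating with the uniform bounds on
high derivatives, each fixed derivative $\partial^\gamma_aF$ varies by
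$O(\eps^\xi)$.

Suppose that $F(A,B;\cdot)$ vanishes at $a$ but not identically. Then for some
multi-index $\gamma$, index $i$ and integer $M$,
\[
\partial^\gamma F=0,\qquad|\partial_i\partial^\gamma F|\ge1/M\qquad\text{at }a .
\]
A fixed representative of the product containing $(A,B)$ then satisfies
$|\partial^\gamma F|\lesssim\eps^\xi$ and $|\partial_i\partial^\gamma F|\ge1/2M$
at $a$. Since higher derivatives are bounded, this confines $a$ to a set of
measure $O(\eps^\xi)$. The total measure is $O(\eps^{\xi-2\delta})$, which
tends to zero. We take the union over the countably many $w,w',\gamma,i,M$ and
balls, and discard these radii.

\medskip\noindent\emph{Step 2: identities have time-reversed tails.}
Call a word \emph{typical} for a set if it belongs to the set, contains every
finite word, and for each large $m$ agrees with some other member in exactly
its first $m$ letters. Almost every member of a set is typical. This follows
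from ergodicity, the density theorem for cylinders, the Gibbs property and
$n\ge3$.

Assume $\mu(Z)>0$. Let $B$ be typical for $Z$, and let $B'\in Z$ share with it
exactly the prefix $E_B$ of length $m$. Let $A,A'$ be corresponding
left-infinite words ending in $e$. By Step 1, $F(A,B)=F(A',B')=0$ for all
radii, so
\[
F(A,B')-F(A,B)=F(A,B')-F(A',B').
\]
The left side is a quantity ${\cal Q}$ with block $E_B$, and so is nonzero.
Thus $A\ne A'$, and the right side is a quantity ${\cal Q}$ whose block is
their longest common suffix $E_A$.

Now let the radii tend to zero at independent rates. Lemma \ref{four}(a) shows
that $E_A$ and $E_B$ contain each letter equally often. In particular
$|E_A|=m$. Comparing $m$ with $m+1$, we see that $\bar A$ and $B$ agree from
some place on.

Hence $B=b\omega$ and $\bar A=b'\omega$ with $|b|=|b'|$. Put $U=\bar b'wb$ and
$U'=\bar b'w'b$. Clearly $U'\ne U$. Also $U'\ne\bar U$, for otherwise $b=b'$
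and $w'=\bar w$, which was excluded. There are countably many choices of
$b,b'$. So for one pair with $U'\notin\{U,\bar U\}$ the identity
\begin{equation}\label{loop}
L(\bar\omega U\omega)=L(\bar\omega U'\omega)\qquad\text{for all }a\in{\cal U}
\end{equation}
holds on a set $Z_1$ of words $\omega$ of positive measure.

\medskip\noindent\emph{Step 3: expansion of \eqref{loop} to second order.}
Let $\omega$ be typical for $Z_1$. Take all radii equal and small, and use this
radius as the unit of length. Let $\Psi_j$ be the length function of the future
$\omega_{j+1}\omega_{j+2}\dots$ on $\partial D_{\omega_j}$. We restrict it to
the arc where the ray leaves with $\cos\varphi\ge c_0$, where $c_0$ is half the
lower bound for actual reflections. Up to constants,
\[
\Psi_j(s)=\min_{s'}\,[h(s,s')+\Psi_{j+1}(s')],
\]
where $h$ is the distance between the two boundary points.

The maps $s\mapsto s'$ have exponentially contracting compositions, so they can
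be linearized along the ray $\bar\omega U\omega$. Define a coordinate $t$ on
the $j$th arc as the limit, for $i\to\infty$, of the displacement of the $i$th
image from this ray, divided by its derivative at the ray. These coordinates
are uniformly smooth. In them the maps are $t\mapsto\nu_jt$.

Let $\omega'\in Z_1$ agree with $\omega$ in exactly $m$ letters, and let $g_j$
be the resulting change of $\Psi_j$. Put
$\eps_j=1/\Lambda_{\omega_{j+1}\dots\omega_m}\asymp|\nu_j\cdots\nu_{m-1}|$. By
Lemma \ref{four}(b), all derivatives of $g_j$ are $O(\eps_j)$. Also
$|g_j'(0)|\asymp\eps_j$ once $m-j$ exceeds a constant, and we consider only
such $j$. Perturbing the minimum to second order gives
\begin{equation}\label{rec}
g_j(t)=g_{j+1}(\nu_jt)-\tfrac12\Omega_j(t)\,g_{j+1}'(\nu_jt)^2+O(\eps_j^3),
\qquad\Omega_j(t)=\frac{-\nu_j}{(\partial_t\partial_{t'}h)(t,\nu_jt)},
\end{equation}
with the remainder in $C^3$.

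In the supremum norm, \eqref{rec} gives
$\|g_j^{(r)}\|\le|\nu_j|^r\|g_{j+1}^{(r)}\|+O(\eps_j^2)$ for $r=2,3$. By
iteration, $\|g_j''\|\lesssim(m-j)\eps_j^2$ and $\|g_j'''\|\lesssim\eps_j^2$.
Inserting these bounds in \eqref{rec}, the ratio $N_j=g_j''(0)/g_j'(0)^2$ obeys
\[
N_j=N_{j+1}+q_j+O\big((m-j)\eps_j\big),\qquad q_j=-\frac{\Omega_j''(0)}{2\nu_j^2}.
\]
The errors are summable. The $q_j$ are bounded and independent of $m$. With
$Q_m=\sum_{j<m}q_j$ and $\eps=g_1'(0)$, Taylor's formula gives
\begin{equation}\label{g1}
g_1(t)=g_1(0)+\eps t+\tfrac12Q_m\eps^2t^2+O(\eps^2).
\end{equation}

The ray $\bar\omega U\omega$ meets $D_{\omega_1}$ just after and just before
$U$, at points $t_1,t_2$. Define $t_3,t_4$ likewise for $U'$. These four points
do not depend on $m$. Subtract \eqref{loop} for $\omega$ from \eqref{loop} for
$\omega'$. First-order perturbation of the two minima gives
\[
g_1(t_1)+g_1(t_2)-g_1(t_3)-g_1(t_4)=O(\eps^2).
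\]
With $M_r=t_1^r+t_2^r-t_3^r-t_4^r$, Eq.~\eqref{g1} turns this into
\[
M_1+\tfrac12\eps\,Q_mM_2=O(\eps).
\]
As $m\to\infty$, $\eps$ is exponentially small and $Q_m=O(m)$. Hence $M_1=0$,
and $Q_mM_2$ is bounded. Step 4 shows that $Q_m$ is unbounded, so $M_2=0$ too.

It follows that $\{t_1,t_2\}=\{t_3,t_4\}$. A reflection point together with its
future determines the past. So $\bar\omega U'$ equals $\bar\omega U$ or
$\bar\omega\bar U$. Since $\omega$ is not eventually periodic, $U'=U$ or
$U'=\bar U$. This contradiction proves Lemma \ref{rigid}.

\medskip\noindent\emph{Step 4: $Q_m$ is unbounded.}
The number $q_j$ depends continuously on the itinerary around the place $j$,
and $\omega$ contains arbitrarily long stretches $1212\dots$. So it suffices to
show that $q\ne0$ on the periodic orbit between two unit disks with gap $d$.
There
\begin{align*}
h&=\big[(d+2-\cos s-\cos s')^2+(\sin s-\sin s')^2\big]^{1/2}\\
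&=d+\frac{s^2+s'^2}2+\frac{(s-s')^2}{2d}
+h_{40}(s^4+s'^4)+h_{31}(s^3s'+ss'^3)+h_{22}s^2s'^2+\cdots,
\end{align*}
with
\[
h_{40}=-\frac1{24}-\frac1{6d}-\frac1{4d^2}-\frac1{8d^3},\quad
h_{31}=\frac1{6d}+\frac1{2d^2}+\frac1{2d^3},\quad
h_{22}=-\frac1{2d^2}-\frac3{4d^3}.
\]
By symmetry $s=t-ct^3+\cdots$. Insert the orbit $t\nu^j$ in the stationarity
condition for $\sum_jh(s_j,s_{j+1})$. The linear terms give
$\varrho:=\nu+\nu^{-1}=2+2d$. The cubic terms give
\[
c\,\varrho(\varrho^2-4)=-d\,[8h_{40}+\varrho^3h_{31}+2(\varrho^2-2)h_{22}].
\]
From \eqref{rec},
$\Omega(t)=\nu d\,[1+\nu(3c\varrho+3d\varrho h_{31}+4dh_{22})t^2+\cdots]$.
Therefore
\[
q=\frac{2d^2\,[12h_{40}+6\varrho h_{31}+(\varrho^2+2)h_{22}]}{\varrho^2-4}
=\frac{2d^2}{4d(d+2)}\Big(-\frac12-\frac1d\Big)=-\frac14 .
\]

\subsection{Sum over encounters}

For almost all radii the following non-lattice condition holds:
\begin{equation}\label{NL}
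\text{no real }(\xi,\kappa)\ne0\text{ has }\
\xi\ln\Lambda_p+\kappa L_p\in2\pi\mathbb Z\ \text{ for all periodic orbits }p.
\end{equation}
To see this, form vectors $\ln\Lambda$ and $L$ in $\mathbb R^3$ from the orbits
$12,13,23$. If \eqref{NL} fails, then $\ln\Lambda\cdot(L\times{\bf m})=0$ for
some integer vector ${\bf m}\ne0$. This expression is analytic on ${\cal U}$.
With $d_{ij}$ the gap between two disks, $L_{ij}=2d_{ij}$ and
\[
\Lambda_{ij}+\Lambda_{ij}^{-1}=4(1+d_{ij}/a_i)(1+d_{ij}/a_j)-2 .
\]
So $\ln\Lambda_{ij}+\ln a_i+\ln a_j$ is analytic at $a=0$. If the expression
vanished identically, so would the coefficients of $\ln a_1,\ln a_2,\ln a_3$,
which forces $L\times{\bf m}\equiv0$. This is impossible, because $L$ ranges
over an open set. Hence \eqref{NL} holds almost everywhere. It implies
$\sigma^2>0$, since $\sigma^2=0$ would make $\tau-f/\lambda$ a coboundary
\cite{PP}.

Call a bounded function of finite words \emph{two-ended} if its values on two
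words with the same first $p$ and last $p$ letters differ by $o(1)$, uniformly,
as $p\to\infty$. The next lemma is Lalley's renewal theorem \cite{Lalley} with
an added phase.

\begin{lemma}\label{renew}
Assume \eqref{NL}. There is a positive linear functional ${\cal M}$ on
two-ended functions with the following properties. It is strictly positive on
the indicator of any prescribed beginning and end. Let $\Xi(E,r)$ be two-ended
in $E$, equicontinuous in $r$, and $O(e^{-c|r|})$ with $c>0$. Then as
$t\to\infty$, uniformly for bounded $\kappa$,
\[
\sum_E\Lambda_E^{-\delta}e^{i\kappa L^0_E}\,\Xi(E,\ln\Lambda_E-t)
=e^{i\kappa t/\lambda-\sigma^2\kappa^2t/2}\int{\cal M}[\Xi(\cdot,r)]\,dr+o(1).
\]
\end{lemma}

\begin{proof}
First let $\Xi$ be the indicator that $E$ begins with $P'$ and ends with $P$,
times a function $\psi(r)$ with $\hat\psi\in C_c^\infty$. Write $E=E'P$, and
fix an infinite continuation $\omega$ of $P$. Up to $O(\vartheta^{|P|})$, the
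quantities $\ln(\Lambda_E/\Lambda_P)$ and $L_E^0-L_P^0$ are the sums of $f$ and
$\tau$ over the first $|E'|$ shifts of $E\omega$. After this replacement the
sum becomes, up to $o(1)$ from the short words,
\[
\Lambda_P^{-\delta}e^{i\kappa L_P^0}\lim_{s\downarrow\delta}\frac1{2\pi}
\int\hat\psi(\xi)e^{-i\xi t'}
\big[(1-{\cal L}_{s-i\xi,\kappa})^{-1}1_{P'}\big](P\omega)\,d\xi .
\]
Here $t'=t-\ln\Lambda_P$, and ${\cal L}_{s,\kappa}$ is the transfer operator
with weight $e^{-sf+i\kappa\tau}$ on H\"older functions.

By the complex Ruelle-Perron-Frobenius theorem \cite[Ch.~4]{PP} and \eqref{NL},
$1-{\cal L}_{\delta-i\xi,\kappa}$ is invertible for $(\xi,\kappa)\ne0$. Near
$(s,\kappa)=(\delta,0)$ the bracket equals $r_0(\kappa)/(s-\delta(\kappa))$
plus an analytic function, where $r_0(0)>0$.

For $\kappa$ away from zero the integral tends to zero uniformly, by the
Riemann-Lebesgue lemma. For small $\kappa$ the same is true after the pole is
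subtracted. The pole contributes
\[
r_0(\kappa)\int_0^\infty e^{(\delta(\kappa)-\delta)r}\psi(r-t')\,dr .
\]
Since $\sigma^2>0$, this is negligible unless $\kappa=O(t^{-1/2})$.
Equation \eqref{deltak} now gives the asserted form, with a positive constant.

The case $\kappa=0$ shows that the weights $\Lambda_E^{-\delta}$ have bounded
mass in unit intervals of $\ln\Lambda_E$. We may therefore approximate a
general $\Xi$ by sums of the above products, in the supremum norm with weight
$1+r^2$, and let $|P|\to\infty$. The errors are uniform in $t$ and bounded
$\kappa$. So the constants converge, and their limit defines ${\cal M}$. The
replacement changed the weights by bounded factors only, which gives the strict
positivity.
\end{proof}

\subsection{The autocorrelation}

We can now prove the theorem. Insert \eqref{ray} in \eqref{defC}. The series is
bounded, so the remainder contributes $O(K^{-2})$. Because $b_\alpha$ is real,
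\[
\Big(1+\frac{b_\alpha}{i(k+\kappa/2)}\Big)\Big(1-\frac{b_\alpha}{i(k-\kappa/2)}\Big)
=1+O\big((1+|\alpha|)^2K^{-2}\big).
\]
The diagonal terms thus give $C_{cl}(\kappa)+O(K^{-2})$. Since $\delta>0$, this
error is $o(K^{\delta-2})$.

Without the factors $b$, a pair $\alpha\ne\beta$ contributes
\[
I_{\alpha\beta}=(-1)^{|\alpha|+|\beta|}\big\langle(J_\alpha J_\beta)^{-1/2}
e^{i\kappa(L_\alpha+L_\beta)/2}\,e^{ik\Delta}\big\rangle .
\]
By Lemma \ref{four}(b), $\Delta$ varies over $X\times Y$ by
$O(\Lambda_A^{-1}+\Lambda_B^{-1})$. Consequently one of $|\Delta|$,
$|\nabla_y\Delta|$, $|\nabla_x\Delta|$ is $\gtrsim\eta_{\alpha\beta}$
throughout $X\times Y$. If $w$ or $w'$ is empty, it is the first. We integrate
by parts three times in $k$, $y$ or $x$ accordingly. Lemma \ref{four}(b) and
(R3) control the derivatives of the phase and of the amplitude, and we get
\[
|I_{\alpha\beta}|\lesssim(\Lambda_\alpha\Lambda_\beta)^{-1/2}(1+K\eta_{\alpha\beta})^{-3}.
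\]
By Lemma \ref{count},
\begin{equation}\label{offdiag}
\sum_{\alpha\ne\beta}|I_{\alpha\beta}|
\lesssim\sum_{j\ge0}2^{-3j}{\cal N}(2^j/K)\lesssim K^{\delta-2}.
\end{equation}

The terms containing $b$ obey the same bound with an extra factor
$(1+|\alpha|)(1+|\beta|)/K$. By (H2), words longer than a large multiple of
$\ln K$ contribute $O(K^{-2})$. The others contribute $O(K^{\delta-3}\ln^2K)$.
This proves part (i).

For part (ii), take radii for which Lemma \ref{rigid} and \eqref{NL} hold.
Using ${\cal N}'$ in \eqref{offdiag}, the non-SR pairs contribute
$o(K^{\delta-2})$. For an SR pair the sign $(-1)^{|\alpha|+|\beta|}$ is $+1$.
The exchange $w\leftrightarrow\bar w$ only reverses $\Delta$, so the $k$
average produces $\phi_c(K\Delta)$, where
$\phi_c(z)=\int\phi(t)\cos(tz)\,dt$.

Fix $u,v,w$ in \eqref{SRpair}, and fix $x,y$. Apply Lemma \ref{four}(a) with
\[
P=yu,\quad P'=xv,\quad R=w\bar E\bar vx,\quad R'=\bar w\bar E\bar vx .
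\]
The rays $P'ER$ and $P'ER'$ are time reverses of each other, so their lengths
cancel and ${\cal Q}=\Delta$. By \eqref{corner}, \eqref{Qformula} and (R1), the
functions
\[
{\cal D}=\Lambda_E|\Delta|,\qquad
{\cal A}=\Lambda_E^2(J_\alpha J_\beta)^{-1/2},\qquad
\Theta=\tfrac12(L_\alpha+L_\beta)-2L^0_E
\]
are two-ended. If $E$ does not fit between $u,v$ and $w$, we set ${\cal A}=0$,
${\cal D}=1$, $\Theta=0$. Uniformly, ${\cal D}\asymp1$ and
${\cal A}\lesssim(\Lambda_u\Lambda_v\Lambda_w)^{-1}$. With
$r=\ln(\Lambda_E/K)$, the sum over encounters is
\[
K^{\delta-2}\sum_E\Lambda_E^{-\delta}e^{2i\kappa L_E^0}\;
{\cal A}\,e^{i\kappa\Theta}e^{(\delta-2)r}\phi_c({\cal D}e^{-r}).
\]

Since $\phi_c$ decreases rapidly, Lemma \ref{renew} applies with $t=\ln K$ and
$2\kappa$ in place of $\kappa$. The test functions form a compact family as
$\kappa$ varies, so uniformity is preserved. In the result $e^{i\kappa\Theta}$
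may be replaced by $1$, because $\kappa e^{-2\sigma^2\kappa^2\ln K}\to0$
uniformly. The sum is therefore
\begin{equation}\label{oneloop}
K^{\delta-2}\Big[e^{2i\kappa t_E-2\sigma^2\kappa^2\ln K}\,
{\cal M}[{\cal A}{\cal D}^{\delta-2}]\int_0^\infty z^{1-\delta}\phi_c(z)\,dz+o(1)\Big].
\end{equation}
It is bounded by a constant times
$K^{\delta-2}(\Lambda_u\Lambda_v\Lambda_w)^{-1}$. By dominated convergence we
may sum over $u,v,w$ and average over the probes.

At $\kappa=0$ the same computation applies with $\phi_c$ replaced by the
indicator of $[0,1]$, by approximation from above and below. It shows that the
limit \eqref{defW} exists, and that
\[
W=\frac1{2-\delta}\sum_{u,v,w}\big\langle{\cal M}[{\cal A}{\cal D}^{\delta-2}]\big\rangle .
\]
The sum is finite and its terms are nonnegative. The term with $u,v$ empty and
$w=12$ is positive, so $W>0$. Finally, the Mellin transform of the cosine gives
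\[
\int_0^\infty z^{1-\delta}\phi_c(z)\,dz
=-\Gamma(2-\delta)\cos\frac{\pi\delta}2\int\phi(t)\,t^{\delta-2}\,dt .
\]
Substitution in \eqref{oneloop} yields \eqref{main} and completes the proof.

\section{Discussion and concluding remarks}

The correspondence proposed in Refs.~\cite{Lu,Pance} is more accurate than one
might expect. For the averaged amplitude correlation there is no correction of
order $1/K$, and the corrections to geometrical optics begin at $K^{-2}$. The
first deviation from the RP term is an interference effect. Its exponent is set
by the repeller, so $\delta$ can in principle be read from the decay of the
quantum correction.

The closest rigorous results known to us identify classical limits. Dyatlov and
Guillarmou \cite{DG} found the averaged limits of plane waves, with a remainder
bounded through the escape rate. Ingremeau \cite{Ingremeau} obtained ray
expansions and semiclassical measures in chaotic scattering. These works do not
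identify an interference term. On the classical side, the length difference
within an SR pair was calculated in Refs.~\cite{SR,Spehner}, and estimated
rigorously on hyperbolic surfaces by Huynh and Kunze \cite{HK}.
Lemma \ref{four}(a) is a billiard version of that calculation. The quantity
$q_j$ of Sec.~3.5 is a form of the Anosov cocycle of Hurder and Katok
\cite{HuKa}, whose periodic values are given by first Birkhoff invariants. That
cocycle was applied to dispersing billiards in Ref.~\cite{DLVY}.

The dependence on $\kappa$ in \eqref{main} has the form predicted by Aleiner
and Larkin \cite{AL}, who modeled diffraction by weak small-angle disorder. It
is the Fourier transform of a Gaussian pulse centered at $2t_E$, with variance
$4\sigma^2\ln K$. Here it follows from the Helmholtz equation alone, and
\eqref{deltak} identifies the relevant Lyapunov exponent as that of the Gibbs
measure $\mu$.

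For weakly open cavities, semiclassical theory predicts a relative correction
proportional to $K^{-1}e^{-\gamma_{cl}t_E}$, with $\gamma_{cl}$ the escape rate
\cite{Adagideli}. If the instability is nearly uniform, then
$\gamma_{cl}\approx\lambda(1-\delta)$ and this agrees with $K^{\delta-2}$. The
theorem shows that in the strongly open system the exact exponent is given by
the Hausdorff dimension. It also proves that no other pairs contribute at this
order.

Several questions remain open. The average over the probes is essential to our
proof, and we make no claim for fixed probes. We have not treated the
autocorrelation of the intensity $T(k)$, the quantity fitted in
Ref.~\cite{Lu}, which involves four rays at a time. Part (ii) holds for almost
all radii and does not single out a configuration. For symmetric arrangements
of equal disks only part (i) is proved, and we expect mirror images of loops to
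change the coefficient. Finally, for $\delta\ge1/2$ the sum over $w,w'$ in
Lemma \ref{count} diverges, so a different argument would be needed to reach
weakly open systems.

\end{document}
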